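\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathrsfs}
\usepackage[left=2cm,right=2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfz}{\mathbf z}
\newcommand{\bfF}{\mathbf F}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfphi}{\boldsymbol\varphi}
\newcommand{\bfpsi}{\boldsymbol\psi}
\newcommand{\TN}{\mathcal T^N}
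\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\mf}{\mathfrak F}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\prst}{\mathbb P}
\newcommand{\St}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dxt}{\,\mathrm dx\,\mathrm dt}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Compressible fluids driven by rough transport noise]{Compressible fluids driven by rough transport noise:\\ weak solutions and the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic Navier--Stokes system with constant viscosities in two and three dimensions, driven by a Kraichnan transport noise of small H\"older exponent and arbitrary positive intensity. For every adiabatic exponent $1<\gamma<2$ and all data of finite energy we construct global weak martingale solutions. We prove that, as the viscosity tends to zero, they converge along subsequences, in law and in the strong topology, to weak solutions of the compressible Euler system. No smallness, symmetry or regularity of the limit is assumed, and the limit equations contain no defect measure. The main tool is a new linear estimate: under this noise, a conserved quantity whose flux is merely integrable gains almost one derivative in $L^1$. The estimate replaces the effective viscous flux identity and is uniform in the viscosity. Combined with a truncation of the velocity, it also shows that concentrations of kinetic energy do not contribute to the momentum balance.
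\end{abstract}

\maketitle

\section{Introduction}

We are concerned with a barotropic gas which fills the torus $\TN=\R^N/\mathbb Z^N$, $N=2,3$, and is stirred by a random velocity field. Its density $\vr$ and momentum $\bfm=\vr\bfu$ evolve according to
\begin{align}
\dd\vr+\Div(\vr\bfu)\dt&=\sum_k\Div(\vr\bfQ_k)\circ\dd W_k,\label{eq:1}\\
\dd(\vr\bfu)+\big[\Div(\vr\bfu\otimes\bfu)+\nabla p(\vr)\big]\dt&=\eps\Div\St(\nabla\bfu)\dt+\sum_k\Div(\vr\bfu\otimes\bfQ_k)\circ\dd W_k.\label{eq:2}
\end{align}
The $W_k$ are independent Brownian motions, the $\bfQ_k=\bfQ_k(x)$ are solenoidal vector fields, and
\[
\St(\nabla\bfu)=\mu(\nabla\bfu+\nabla\bfu^\top)+\lambda\Div\bfu\,\mathbb I,\qquad p(\vr)=a\vr^\gamma,
\]
with constants $\mu,\lambda,a>0$ and $\gamma>1$. For $0<\eps\le1$ this is the Navier--Stokes system, and for $\eps=0$ the Euler system. We address two questions which are classical already in the absence of noise.

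\subsubsection*{Existence of weak solutions}
Deterministic weak solutions of finite energy were constructed by Lions \cite{Li} and, for $\gamma>N/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}; see \cite{PW} for $N=2$, $\gamma=1$. In three dimensions this condition leaves out most of the physical range $1<\gamma\le5/3$, because the kinetic energy may concentrate. An extension to $\gamma>4/3$ is announced in \cite{Pre}. We know of no three-dimensional result with constant viscosities which allows $\gamma$ to be arbitrarily close to $1$.

\subsubsection*{The inviscid limit}
Do solutions converge to a weak solution of the Euler system as $\eps\to0$? In one dimension this was proved by Chen and Perepelitsa \cite{CP} through compensated compactness. In several dimensions convergence is known towards particular targets, such as smooth solutions \cite{Su} and, very recently, planar shocks \cite{CCVW}. For general data it has been obtained only under an unproved hypothesis of Kolmogorov type, which postulates some fractional regularity uniformly in $\eps$, see Chen and Glimm \cite{CG}. The energy bounds alone allow oscillations and concentrations, and lead to measure-valued solutions.

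\subsubsection*{Transport noise}
Noise of the above form models unresolved turbulent scales \cite{Ho,Kr}, and it can improve the behaviour of an equation \cite{FGP,FL,Ag}. For \eqref{eq:1}--\eqref{eq:2} with $\gamma>N/2$, martingale solutions were obtained in \cite{BFHZ} for constant fields $\bfQ_k$, and by Breit, Feireisl, Hofmanov\'a and Mucha \cite{BFHM} for finitely many smooth fields. The latter paper is our starting point. Boadi, Breit and Moyo \cite{BBM} showed that the inviscid limit of those solutions is a dissipative measure-valued solution, with defect measures in the pressure and in the convective term. These results match the classical deterministic theory, but draw no benefit from the noise.

\medskip

We show that both questions have a positive answer when the noise is rough in space. We take the incompressible Kraichnan noise \cite{Kr} with a small H\"older exponent $\alpha$. It is fixed independently of the data and of the viscosity, and its intensity may be arbitrarily small. Our main result, Theorem~\ref{thm:main}, states that for $1<\gamma<2$ and all data of finite energy:
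\begin{itemize}
\item the Navier--Stokes system has weak martingale solutions on any time interval;
\item as $\eps\to0$, their densities and momenta converge strongly along a subsequence, and the limit is a weak solution of the Euler system.
\end{itemize}
To our knowledge this is the first convergence result of its kind for the multi-dimensional compressible Navier--Stokes equations with general large data.

That Kraichnan noise produces Sobolev regularity was discovered by Coghi and Maurelli \cite{CM} and by Galeati, Grotto and Maurelli \cite{GGM}. This \emph{anomalous regularisation} was developed further in \cite{DGP}, which also treats Dirac initial data, in \cite{Ro,LT} on the torus, and in \cite{BG,GLP} for active scalars. The estimates through which this theory handles source terms are Hilbertian. The momentum flux in \eqref{eq:2}, however, is bounded only in $L^1$. For such a flux they control a norm of negative order, which does not detect oscillations.

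Our first step is therefore a theory in $L^1$ (Theorem~\ref{thm:lin}). We split the flux at a scale much finer than the scale of observation. The coarse part acts as a superposition of dipoles. Each dipole is smoothed in $L^2$ and stays localised in space, so it is smoothed in $L^1$. The fine part is negligible in a negative Sobolev norm. As a result $\vr$ and $\bfm$ have any order of differentiability below $1-(N+2)\alpha$, uniformly in $\eps$. Thus a form of the Kolmogorov hypothesis becomes a theorem, and oscillations are excluded. Iterating the estimate in the continuity equation gives higher integrability of the pressure.

It remains to deal with concentrations of $\vr\bfu\otimes\bfu$. We do not exclude them. Instead we prove that they cancel in the equation, in the spirit of DiPerna and Majda \cite{DM}. For this we renormalise the momentum equation in the velocity, an idea introduced by Lacroix-Violet and Vasseur \cite{LV} for degenerate viscosities. It produces the product of $\nabla p(\vr)$ with a bounded function of $\bfu$. In \cite{LV} the pressure gradient is a function, whereas we have no uniform bound on any gradient. We estimate the product as a Young integral \cite{Yo}, using that the fractional regularities of the two factors add up to more than one.

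Section~\ref{s:2} contains the setting and the main results. The linear theory is developed in Section~\ref{s:3}. In Section~\ref{s:4} we solve an approximate system and derive uniform estimates. Both limit passages are carried out in Section~\ref{s:5}.

\section{Problem formulation and main results}\label{s:2}

\subsection{Stratonovich integration}
Fix an intensity $\nu>0$ and an exponent $0<\alpha<1/2$, and set
\[
s=1-\alpha,\qquad \ZZ=2\pi\mathbb Z^N\setminus\{0\}.
\]
From each pair $\pm\xi$ in $\ZZ$ choose one element $\xi$, and an orthonormal basis $\bfe_{\xi,1},\dots,\bfe_{\xi,N-1}$ of $\xi^\perp$. Let $(\bfQ_k)_{k\in\N}$ be an enumeration of the fields
\[
\sqrt{2\nu}\,|\xi|^{-N/2-\alpha}\bfe_{\xi,i}\cos(\xi\cdot x),\qquad \sqrt{2\nu}\,|\xi|^{-N/2-\alpha}\bfe_{\xi,i}\sin(\xi\cdot x).
\]
They are solenoidal, satisfy $\sum_k\|\bfQ_k\|_{L^\infty}^2<\infty$, and have the Kraichnan covariance
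\begin{equation}\label{eq:cov}
\sum_k\bfQ_k(x)\otimes\bfQ_k(y)=\nu\sum_{\xi\in\ZZ}\frac1{|\xi|^{N+2\alpha}}\Big(\mathbb I-\frac{\xi\otimes\xi}{|\xi|^2}\Big)e^{i\xi\cdot(x-y)}.
\end{equation}
For $n\in\N\cup\{\infty\}$ let $\KK_n$ be the set of indices belonging to frequencies $|\xi|\le2\pi n$. By the symmetries of the lattice, $\sum_{k\in\KK_n}\bfQ_k(x)\otimes\bfQ_k(x)=2\kappa_n\mathbb I$ for a constant $\kappa_n$. We put $\kappa=\kappa_\infty$. For finite $n$,
\begin{equation}\label{eq:tail}
\delta_n:=\kappa-\kappa_n>0,\qquad \sum_{k\notin\KK_n}\|\bfQ_k\|_{L^\infty}^2=4N\delta_n\to0\quad\text{as }n\to\infty .
\end{equation}
As in \cite{BFHM}, the Stratonovich differential is defined through its It\^o form, which here reads
\[
\sum_{k\in\KK_n}\Div(w\bfQ_k)\circ\dd W_k=\sum_{k\in\KK_n}\Div(w\bfQ_k)\,\dd W_k+\kappa_n\Delta w\dt .
\]
For vector fields it is applied to each component.

\subsection{The concept of solution}
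Let $I=[0,T]$ with $T>0$ arbitrary. The energy is
\[
\mathscr E(\vr,\bfm)=\int_{\TN}\Big(\frac{|\bfm|^2}{2\vr}+P(\vr)\Big)\dx,\qquad P(\vr)=\frac a{\gamma-1}\vr^\gamma ,
\]
where the integrand is extended to $\vr=0$ as a convex lower semicontinuous function. Finite energy thus forces $\bfm=0$ on the vacuum set, and there we put $\bfm/\vr=0$. The initial data are deterministic and satisfy
\begin{equation}\label{eq:data}
\vr_0\ge0,\qquad M:=\int_{\TN}\vr_0\dx>0,\qquad \mathscr E_0:=\mathscr E(\vr_0,\bfm_0)<\infty .
\end{equation}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let
\[
T_K(\bfu)=\chi(|\bfu|/K)\bfu\quad(1\le K<\infty),\qquad T_\infty(\bfu)=\bfu .\]
For smooth test functions $\psi,\bfpsi$ on $\TN$ we define the residuals
\begin{align*}
\mathscr C(t,\psi)&=\int_{\TN}\vr\psi\dx\Big|_0^t-\int_0^t\!\int_{\TN}\big(\bfm\cdot\nabla\psi+\kappa\vr\Delta\psi\big)\dxt'+\sum_k\int_0^t\!\int_{\TN}\vr\bfQ_k\cdot\nabla\psi\dx\,\dd W_k,\\
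\mathscr M_K(t,\bfpsi)&=\int_{\TN}\bfm\cdot\bfpsi\dx\Big|_0^t-\int_0^t\!\int_{\TN}\Big(T_K\Big(\frac{\bfm}{\vr}\Big)\otimes\bfm+p(\vr)\mathbb I-\eps\St(\nabla\bfu)\Big):\nabla\bfpsi\dxt'\\
&\qquad-\kappa\int_0^t\!\int_{\TN}\bfm\cdot\Delta\bfpsi\dxt'+\sum_k\int_0^t\!\int_{\TN}\bfm\otimes\bfQ_k:\nabla\bfpsi\dx\,\dd W_k .
\end{align*}

\begin{Definition}\label{def}
Let $\eps\in(0,1]$. A \emph{dissipative martingale solution} of \eqref{eq:1}--\eqref{eq:2} consists of a stochastic basis $(\Omega,\mf,(\mf_t),\prst)$ satisfying the usual conditions and of processes $\vr,\bfm,\bfu,W$ with the following properties.
\begin{enumerate}[(a)]
\item $W=(W_k)$ is a sequence of independent $(\mf_t)$-Wiener processes.
\item $(\vr,\bfm)$ is adapted, has paths in $C_{\rm weak}(I;L^\gamma\times L^{\frac{2\gamma}{\gamma+1}})$ and starts from $(\vr_0,\bfm_0)$, and $\vr\ge0$.
\item $\bfu$ is progressively measurable, has paths in $L^2(I;W^{1,2})$, and $\bfm=\vr\bfu$.
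\item For all smooth $\psi,\bfpsi$ we have $\mathscr C(\cdot,\psi)=0$ and $\mathscr M_\infty(\cdot,\bfpsi)=0$ on $I$, $\prst$-a.s.
\item $\prst$-a.s., for all $t\in I$,
\begin{equation}\label{eq:en}
\mathscr E(\vr(t),\bfm(t))+\eps\int_0^t\!\int_{\TN}\St(\nabla\bfu):\nabla\bfu\dxt'\le\mathscr E_0 .
\end{equation}
\end{enumerate}
For $\eps=0$ the definition is the same, with $\bfu$, item (c) and the viscous terms omitted.
\end{Definition}

This is the notion used in \cite{BFHM}, except that we take the energy inequality in integrated form.

Throughout, constants $C,c>0$ may depend on $N,T,\alpha,\nu,a,\gamma,\mu,\lambda,M,\mathscr E_0$ and on the exponents involved. They never depend on $\eps$, $n$ or $K$. If $\vr$ has mass $M$ and \eqref{eq:en} holds, then $|\{\vr\ge M/2\}|\ge c$ by H\"older's inequality. Since $\int\St(\nabla\bfu):\nabla\bfu\dx\ge\mu\|\nabla\bfu\|_{L^2}^2$, Poincar\'e's inequality gives
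\begin{equation}\label{eq:u}
\eps\int_I\|\bfu\|_{W^{1,2}}^2\dt\le C\qquad\prst\text{-a.s.}
\end{equation}

\subsection{Flow transformation}\label{s:flow}
The rough noise does not generate a flow of maps, but its truncations do. For finite $n$ the equation
\begin{equation}\label{eq:flow}
\dd\bfphi=-\sum_{k\in\KK_n}\bfQ_k(\bfphi)\circ\dd W_k,\qquad\bfphi(0,x)=x,
\end{equation}
defines an adapted flow of smooth volume preserving diffeomorphisms, all of whose spatial derivatives are H\"older continuous in time \cite{Ku}. Following \cite{BFHM}, we write $\mathcal A^{\bfphi}w=[\mathcal A(w\circ\bfphi^{-1})]\circ\bfphi$ for a differential operator $\mathcal A$.

Consider the linear It\^o equation
\begin{equation}\label{eq:lin}
\dd w=(\kappa\Delta w+f)\dt+\sum_{k\in\KK_n}\Div(w\bfQ_k)\,\dd W_k,\qquad w(0)=w_0,
\end{equation}
in the sense of distributions, with $w_0$ deterministic. For $n=\infty$ it is the transport equation with source $f$. For finite $n$, the function $\bar w=w\circ\bfphi$ solves the uniformly parabolic equation $\partial_t\bar w=\delta_n\Delta^{\bfphi}\bar w+f\circ\bfphi$. We use the following standard facts for finite $n$, see \cite{Kry,Ku}.
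\begin{enumerate}[(S1)]
\item For $b\in\R$, $w_0\in W^{-b,2}$ and progressively measurable $f\in L^2(\Omega\times I;W^{-1-b,2})$, there is a unique solution in $L^2(\Omega;C(I;W^{-b,2}))\cap L^2(\Omega\times I;W^{1-b,2})$.
\item It is given by $w(t)=S_{t,0}w_0+\int_0^tS_{t,t'}f(t')\dt'$. The family of random linear operators $(S_{t'+\tau,t'})_{\tau\ge0}$ is independent of $\mf_{t'}$, and its law does not depend on $t'$.
\item Each $S_{t,t'}$ preserves positivity and mass, and so is a contraction on $L^1$. Taking expectations in \eqref{eq:lin} gives $\E|S_{t,0}w_0|\le\E S_{t,0}|w_0|=e^{\kappa t\Delta}|w_0|$.
\end{enumerate}

\subsection{Main results}
We write $D_hw=w(\cdot+h)-w$ for $h\in\R^N$. The first result concerns all solutions.

\begin{Theorem}[Regularity uniform in the viscosity]\label{thm:reg}
Let $\gamma>1$ and $0<\sigma<1-(N+2)\alpha$. There is a constant $C$ such that every dissipative martingale solution, with any $\eps\in[0,1]$, satisfies
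\[
\E\int_I\big(\|D_h\vr\|_{L^1}^2+\|D_h\bfm\|_{L^1}^2\big)\dt\le C|h|^{2\sigma}\qquad\text{for all }h\in\R^N .
\]
\end{Theorem}

The constant depends on the data only through mass and energy. Without noise such a bound is false, as shown by the shear flows $\vr=1$, $\bfu=e^{-\mu t}\sin(2\pi jx_2)\bfe_1$ with $\eps=(2\pi j)^{-2}$.

\begin{Theorem}\label{thm:main}
Let $N=2,3$ and $1<\gamma<2$. There is $\alpha_0=\alpha_0(N,\gamma)>0$ such that the following holds for all $0<\alpha<\alpha_0$, all $\nu>0$ and all data \eqref{eq:data}.
\begin{enumerate}[{\rm(a)}]
\item \emph{Existence.} For every $\eps\in(0,1]$ there is a dissipative martingale solution of \eqref{eq:1}--\eqref{eq:2} which satisfies
\begin{equation}\label{eq:nc}
\E\sup_{t\in I}\bigg|\int_0^t\!\int_{\TN}\vr\big(\bfu-T_K(\bfu)\big)\otimes\bfu:\nabla\bfpsi\dxt'\bigg|\le CK^{-\beta}\|\bfpsi\|_{C^2}
\end{equation}
for all $K\ge1$ and all smooth $\bfpsi$. Here $C$ and $\beta>0$ do not depend on $\eps$.
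\item \emph{Inviscid limit.} Let $\eps_j\to0$. Let $(\vr_j,\bfm_j,\bfu_j,W_j)$ be the solutions from {\rm(a)} with $\eps=\eps_j$, or any dissipative martingale solutions obeying \eqref{eq:nc} with common $C$ and $\beta$. Then, along a subsequence, there are random variables $(\tilde\vr_j,\tilde\bfm_j,\tilde W_j)$ on a probability space $\tilde\Omega$, with the same laws as $(\vr_j,\bfm_j,W_j)$, such that
\begin{equation}\label{eq:strong}
\tilde\vr_j\to\tilde\vr\ \text{ in }L^\gamma(\tilde\Omega\times I\times\TN),\qquad \tilde\bfm_j\to\tilde\bfm\ \text{ in }L^{\frac{2\gamma}{\gamma+1}}(\tilde\Omega\times I\times\TN),
\end{equation}
and $\tilde W_j\to\tilde W$ almost surely in $C(I)^{\N}$. The limit $(\tilde\vr,\tilde\bfm,\tilde W)$ is a dissipative martingale solution of the Euler system, in the sense of Definition~\ref{def} with $\eps=0$.
\end{enumerate}
\end{Theorem}

The threshold $\alpha_0$ is explicit. As $1<\gamma<2$, we can choose $r$ with
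\begin{equation}\label{eq:r}
2-\frac1\gamma<r\le\gamma,\quad r<\frac32,\qquad\text{and set}\qquad q=\frac r{2-r},\quad\vartheta=\frac\gamma2-\frac{\gamma-1}{2(r-1)} .
\end{equation}
Elementary computations give
\begin{equation}\label{eq:exps}
q>2\gamma-1>\gamma,\qquad 0<\vartheta<\min\{\gamma-1,2-\gamma\},\qquad \frac1r+\frac{\gamma-1-\vartheta}q+\vartheta=1 .
\end{equation}
All we require of $\alpha$ is that there be a number $\sigma$ with
\begin{equation}\label{eq:sigma}
\max\Big\{N\Big(1-\frac1r\Big),\frac1{1+\vartheta}\Big\}<\sigma<1-(N+2)\alpha .
\end{equation}
The maximum is less than $1$, so this holds for small $\alpha$. We then take $\beta=2(\sigma(1+\vartheta)-1)\in(0,1)$. For $N=3$, the choice $r=7/5$ gives $\alpha_0=1/35$ when $\gamma=7/5$, and $r=13/9$ gives $\alpha_0=1/65$ when $\gamma=5/3$.

\begin{Remark}
Condition \eqref{eq:nc} serves only to identify the convective term. The convergence \eqref{eq:strong}, and with it that of the pressure, holds along a subsequence of \emph{any} sequence of dissipative martingale solutions with $\eps_j\to0$.
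\end{Remark}

\begin{Remark}
We do not prove that the limit is unique, nor that the kinetic energies converge. The range of $\alpha$ is not claimed to be optimal, and it is far from the value $2/3$ associated with Kolmogorov scaling. The proof gives no information on smooth noise or on the deterministic problem.
\end{Remark}

\section{The linear equation}\label{s:3}

Let $X_l$ be the space of progressively measurable processes in $L^2(\Omega\times I;L^l(\TN))$. Let $(\Pi_j)_{j\ge0}$ be smooth Littlewood--Paley blocks, localising to $|\xi|\sim2^j$ and summing to the identity on functions with mean zero. Their kernels have mean zero, so Minkowski's and Bernstein's inequalities give, for $0<\sigma<1$,
\begin{gather}
c\sup_j2^{j\sigma}\|\Pi_jw\|_{X_l}\le[w]_{\sigma,l}:=\sup_{h\ne0}|h|^{-\sigma}\|D_hw\|_{X_l}\le C\sup_j2^{j\sigma}\|\Pi_jw\|_{X_l},\label{eq:LP}\\
\Big\|w-\int_{\TN}w\dx\Big\|_{X_{l'}}\le C[w]_{\sigma,l}\qquad\text{if}\quad0\le N\Big(\frac1l-\frac1{l'}\Big)<\sigma .\label{eq:emb}
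\end{gather}
The aim of this section is the following estimate.

\begin{Theorem}\label{thm:lin}
Let $0<\sigma<1-(N+2)\alpha$, $1\le l\le2$ and $n\in\N\cup\{\infty\}$. If $w_0\in L^l$ and $f=\Div\bfF$ with $\bfF\in X_l$, then \eqref{eq:lin} has exactly one solution in $X_1$, and
\begin{equation}\label{eq:main}
[w]_{\sigma,l}\le C\big(\|w_0\|_{L^l}+\|\bfF\|_{X_l}\big).
\end{equation}
If $n<\infty$, $w_0=0$ and $f\in X_1$, then
\begin{equation}\label{eq:source}
\E\int_I\|D_hw\|_{L^1}\dt\le C|h|^\sigma\,\E\int_I\|f\|_{L^1}\dt .
\end{equation}
The constants are independent of $n$.
\end{Theorem}

\subsection{Estimates in negative Sobolev spaces}
We use the seminorms $|w|_b^2=\sum_{\xi\in\ZZ}|\xi|^{2b}|\hat w(\xi)|^2$. For $\xi\ne\xi'$ in $\R^N$ define
\[
J(\xi,\xi')=\nu\,\frac{|\xi\wedge\xi'|^2}{|\xi-\xi'|^{N+2+2\alpha}},
\]
and put $J(\xi,\xi)=0$. This kernel is symmetric, homogeneous of degree $2s-N$, and vanishes when an argument is zero. By \eqref{eq:cov},
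\[
\sum_k\big|\xi\cdot\widehat{w\bfQ_k}(\xi)\big|^2=\sum_{\xi'\in\ZZ}J(\xi,\xi')|\hat w(\xi')|^2,\qquad\sum_{\xi'\in\ZZ}J(\xi,\xi')=2\kappa|\xi|^2\qquad(\xi\in\ZZ).
\]
Restricting the first sum to $k\in\KK_n$ makes it smaller. Hence, by It\^o's formula, the spectrum $E_\xi=\E|\hat w(\xi)|^2$ of a solution of \eqref{eq:lin} satisfies, for every $n\le\infty$,
\begin{equation}\label{eq:spec}
\frac{\dd}{\dd t}E_\xi\le\sum_{\xi'\in\ZZ}J(\xi,\xi')(E_{\xi'}-E_\xi)+2\,\E\big[|\hat f(\xi)||\hat w(\xi)|\big].
\end{equation}
For $b<N/2$ the next lemma is the anomalous regularisation estimate of \cite{CM,GGM}. We need it on the torus and for larger $b$, so we include a proof. The inversion used in it is familiar from fractional Hardy inequalities.

\begin{Lemma}\label{lem:H}
Let $n<\infty$ and $0<b<N/2+s$. For $0\le t_0\le t_1\le T$, the solution in {\rm(S1)} satisfies
\[
\E|w(t_1)|_{-b}^2+\E\int_{t_0}^{t_1}|w|_{s-b}^2\dt\le C\,\E|w(t_0)|_{-b}^2+C\,\E\int_{t_0}^{t_1}|f|_{-s-b}^2\dt .
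\]
\end{Lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:lyap}
\sum_{\xi'\in\ZZ}J(\xi,\xi')\big(|\xi|^{-2b}-|\xi'|^{-2b}\big)\ge c|\xi|^{2s-2b}-C|\xi|^{-2b},\qquad\xi\in\ZZ .
\end{equation}
Put $\bfe=\xi/|\xi|$ and $G_{\bfe}(z)=J(\bfe,z)(1-|z|^{-2b})$. The left-hand side is $|\xi|^{2s-2b}$ times the Riemann sum $|\xi|^{-N}\sum_{\xi'\in\ZZ}G_{\bfe}(\xi'/|\xi|)$.

Since $|\bfe\wedge z|\le\min\{|z|,|z-\bfe|\}$, the function $|G_{\bfe}|$ is bounded by $C|z|^{2-2b}$ near $0$, by $C|z-\bfe|^{1-N-2\alpha}$ near $\bfe$, and by $C|z|^{-N-2\alpha}$ near infinity. These majorants are integrable in the respective regions. The singular points $0$ and $\bfe$ are nodes of the rescaled lattice and do not contribute to the sum. So the contributions of small neighbourhoods of $0$, $\bfe$ and infinity are small, uniformly in $\xi$. Elsewhere $G_{\bfe}$ is Lipschitz continuous, uniformly in $\bfe$. As $|\xi|\to\infty$, the Riemann sum therefore converges to $(2\pi)^{-N}\int G_{\bfe}\,\dd z$, a number which does not depend on $\bfe$.

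We have $J(\bfe,z/|z|^2)=|z|^{N-2s}J(\bfe,z)$. Substituting $z/|z|^2$ for $z$ in the unit ball, we find
\[
\int_{\R^N}G_{\bfe}\,\dd z=\int_{|z|>1}J(\bfe,z)\big(1-|z|^{-2b}\big)\big(1-|z|^{2b-N-2s}\big)\,\dd z>0 .
\]
This proves \eqref{eq:lyap} for large $|\xi|$. The finitely many other $\xi$ are absorbed in $C$.

Now multiply \eqref{eq:spec} by $|\xi|^{-2b}$ and sum over $\xi$. The double sum may be rearranged, because $\E\int_I|w|_{1-b}^2\dt<\infty$. The symmetry of $J$ and \eqref{eq:lyap} yield
\[
\frac{\dd}{\dd t}\E|w|_{-b}^2+c\,\E|w|_{s-b}^2\le C\,\E|w|_{-b}^2+2\,\E\big[|f|_{-s-b}|w|_{s-b}\big],
\]
and we conclude by Young's inequality and Gronwall's lemma.
\end{proof}

\subsection{Localised data}
From now on $(N+2)\alpha<1$, and we set $\sigma_1=1-(1+N/2)\alpha=s-N\alpha/2$.

\begin{Lemma}\label{lem:loc}
Let $n<\infty$, $N/2<b<N/2+s$ and $0<\tau\le T$. Let $w_0$ be smooth and supported in a ball of radius $\sqrt\tau$. Then for all $L\ge1$ and $h\in\R^N$,
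\[
\bigg(\int_{\tau/2}^\tau\E\|D_hS_{t,0}w_0\|_{L^1}^2\dt\bigg)^{1/2}\le CL^{N/2}|h|^{\sigma_1}\tau^{-\frac{b-N/2}{2s}}|w_0|_{-b}+C\tau^{1/2}e^{-cL^2}\|w_0\|_{L^1}.
\]
\end{Lemma}

\begin{proof}
Let $w(t)=S_{t,0}w_0$. Suppose $0<b''\le b'\le b$, $b'-b''\le s$ and $t_0<t_1$. By Lemma~\ref{lem:H} there is $t\in(t_0,t_1)$ with
\[
\E|w(t)|_{-b'}^2+(t_1-t_0)\,\E|w(t)|_{s-b'}^2\le C\,\E|w(t_0)|_{-b'}^2 .
\]
Interpolating, and applying Lemma~\ref{lem:H} with $b''$ on $[t,t_1]$, we obtain
\[
\E|w(t_1)|_{-b''}^2\le C(t_1-t_0)^{-(b'-b'')/s}\,\E|w(t_0)|_{-b'}^2 .
\]
Finitely many such steps, on equal subintervals of $[0,\tau/2]$, lead from the index $b$ to $N\alpha/2$. A last application of Lemma~\ref{lem:H} gives
\begin{equation}\label{eq:smooth}
\int_{\tau/2}^\tau\E|w|_{\sigma_1}^2\dt\le C\tau^{-(b-N\alpha/2)/s}|w_0|_{-b}^2 .
\end{equation}

Let $B$ be the ball of radius $2L\sqrt\tau$ concentric with the given one. By the Cauchy--Schwarz inequality on $B\cup(B-h)$,
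\[
\|D_hw\|_{L^1}\le C(L\sqrt\tau)^{N/2}|h|^{\sigma_1}|w|_{\sigma_1}+2\|w\|_{L^1(\TN\setminus B)} .
\]
The first term is controlled by \eqref{eq:smooth}, since $N/2-(b-N\alpha/2)/s=-(b-N/2)/s$. For the second, (S3) and the Gaussian decay of the heat kernel give, for $t\le\tau$,
\[
\E\|w(t)\|_{L^1(\TN\setminus B)}^2\le\|w_0\|_{L^1}\int_{\TN\setminus B}e^{\kappa t\Delta}|w_0|\dx\le Ce^{-cL^2}\|w_0\|_{L^1}^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
Let $\zeta_\ell$ be a standard mollifier supported in the ball of radius $\ell\le1/4$. The letter $\tau$ runs over the numbers $2^{-i}T$, $i\ge0$, and $\iota>0$ is a small number depending on $\sigma$. In Steps 1--3, $n$ is finite and $w$ is the solution from (S1).

\smallskip
\emph{Step 1: initial data in $L^1$.} By periodicity and the triangle inequality we may assume $|h|\le1/4$. Let $\ell\le|h|$ and $y\in\TN$. For $\tau\ge|h|^2$ apply Lemma~\ref{lem:loc} to $\zeta_\ell(\cdot-y)$, with $b=N/2+\iota$ and $L=\log(1/|h|)$. Note that $|\zeta_\ell|_{-b}\le C$. For $t\le|h|^2$ use the contraction property (S3). Summing over $\tau$,
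\[
\|D_hS_{\cdot,0}\zeta_\ell(\cdot-y)\|_{X_1}\le CL^{N/2}|h|^{\sigma_1-\iota/s}+C|h|\le C|h|^\sigma .
\]
By Minkowski's inequality the same bound, multiplied by $\|w_0\|_{L^1}$, holds for the datum $w_0*\zeta_\ell$. Letting $\ell\to0$ we get
\begin{equation}\label{eq:init}
\|D_hS_{\cdot,0}w_0\|_{X_1}\le C|h|^\sigma\|w_0\|_{L^1}.
\end{equation}
By (S2) this applies, conditionally on $\mf_{t'}$, to $S_{\cdot,t'}f(t')$. The Cauchy--Schwarz inequality and integration in $t'$ give \eqref{eq:source}.

\smallskip
\emph{Step 2: fluxes in $L^1$.} Let $w_0=0$ and $\|\bfF\|_{X_1}=1$. Fix $j\ge0$ and set
\[
\ell=\tfrac14\,2^{-j(1+N/2)},\qquad L=\log(1/\ell),\qquad b=N/2+s-\iota .
\]
Write $w=Y+Z$, where $Y$ has the source $\Div(\bfF-\bfF*\zeta_\ell)$, $Z$ has the source $f_\ell=\Div(\bfF*\zeta_\ell)$, and both vanish initially.

We begin with $Y$. Since $|\hat\bfF(\xi)|\le\|\bfF\|_{L^1}$ and $0<1-2\alpha-\iota<1$,
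\[
|\Div(\bfF-\bfF*\zeta_\ell)|_{-s-b}^2\le C\|\bfF\|_{L^1}^2\sum_{\xi\in\ZZ}\frac{\min\{1,\ell|\xi|\}^2}{|\xi|^{N+2(1-2\alpha-\iota)}}\le C\ell^{2(1-2\alpha-\iota)}\|\bfF\|_{L^1}^2 .
\]
Moreover $\|\Pi_jY\|_{L^1}\le\|\Pi_jY\|_{L^2}\le C2^{jN/2}|Y|_{s-b}$. Thus Lemma~\ref{lem:H} gives
\begin{equation}\label{eq:Y}
\|\Pi_jY\|_{X_1}\le C2^{jN/2}\ell^{1-2\alpha-\iota}.
\end{equation}

The source of $Z$ is a superposition of dipoles,
\[
f_\ell(t')=\int_{\TN}\bfF(t',y)\cdot\nabla\zeta_\ell(\cdot-y)\,\dd y,\qquad|\nabla\zeta_\ell|_{-b}\le C\ell^{-\alpha-\iota},\qquad\|\nabla\zeta_\ell\|_{L^1}\le C\ell^{-1}.
\]
For $\tau\ge\ell^2$ let $Z_\tau(t)$ be the part of the Duhamel integral in which $\tau/2<t-t'\le\tau$. By the Cauchy--Schwarz inequality and Fubini's theorem,
\[
\|D_hZ_\tau\|_{X_1}^2\le\tau\int_I\E\int_{I\cap(t'+\tau/2,t'+\tau]}\|D_hS_{t,t'}f_\ell(t')\|_{L^1}^2\dt\dt' .
\]
We condition on $\mf_{t'}$, which freezes $\bfF(t')$ and does not change the law of $S_{\cdot,t'}$. Minkowski's inequality in $y$ and Lemma~\ref{lem:loc} then yield
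\[
\|D_hZ_\tau\|_{X_1}\le CL^{N/2}|h|^{\sigma_1}\tau^{\iota/(2s)}\ell^{-\alpha-\iota}+C\tau e^{-cL^2}\ell^{-1}.
\]
This is summable over $\tau$, and $e^{-cL^2}\le C\ell^2$. In the rest of the Duhamel integral $t-t'\le\ell^2$, so by (S3) its norm in $X_1$ is at most $C\ell$. Hence $\|D_hZ\|_{X_1}\le C|h|^{\sigma_1}\ell^{-\alpha-2\iota}+C\ell$ for all $h$. Averaging against the kernel of $\Pi_j$, we arrive at
\begin{equation}\label{eq:Z}
\|\Pi_jZ\|_{X_1}\le C2^{-j\sigma_1}\ell^{-\alpha-2\iota}+C\ell .
\end{equation}

By the choice of $\ell$, both $2^{jN/2}\ell^{1-2\alpha}$ and $2^{-j\sigma_1}\ell^{-\alpha}$ are comparable to $2^{-j(1-(N+2)\alpha)}$. For small $\iota$, \eqref{eq:Y} and \eqref{eq:Z} therefore give $\|\Pi_jw\|_{X_1}\le C2^{-j\sigma}$. Together with \eqref{eq:LP} and \eqref{eq:init}, this proves \eqref{eq:main} for $l=1$.

\smallskip
\emph{Step 3: interpolation.} Lemma~\ref{lem:H} with $b=\alpha$ gives
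\[
\E\int_I|w|_{1-2\alpha}^2\dt\le C\big(\|w_0\|_{L^2}^2+\|\bfF\|_{X_2}^2\big),
\]
which implies \eqref{eq:main} for $l=2$. The maps $w_0\mapsto D_hw$ and $\bfF\mapsto D_hw$ are linear, and $X_l$ is a mixed-norm Lebesgue space over the progressive $\sigma$-field. The Riesz--Thorin theorem for such spaces \cite{BP} gives \eqref{eq:main} for $1<l<2$.

\smallskip
\emph{Step 4: the case $n=\infty$.} Let $w_n$ be the solutions for finite $n$ with the given $w_0$ and $\bfF$. They have the same mean as $w_0$. By \eqref{eq:emb} they are bounded in $X_{l'}$ for some $l'>1$, so a subsequence converges weakly. The It\^o integral is linear and bounded, hence weakly continuous, and the modes $k\notin\KK_n$ are negligible by \eqref{eq:tail}. So the limit solves \eqref{eq:lin} with $n=\infty$. It satisfies \eqref{eq:main} by lower semicontinuity.

For uniqueness we use the maximum principle argument of \cite{BFM,Ga}. Let $w\in X_1$ be a solution with $w_0=0$ and $f=0$. By \eqref{eq:spec}, the numbers $A_\xi=\int_Ie^{-t}E_\xi\dt\ge0$ satisfy
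\[
A_\xi\le\sum_{\xi'\in\ZZ}J(\xi,\xi')(A_{\xi'}-A_\xi).
\]
The Riemann--Lebesgue lemma and dominated convergence show that $A_\xi\to0$ as $|\xi|\to\infty$. Thus $A_\xi$ attains its maximum, and at that point the right-hand side is non-positive. Hence all $A_\xi$ vanish. As $w$ has mean zero, $w=0$.\qed

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The density and the components of the momentum solve \eqref{eq:lin} with $n=\infty$. The fluxes are $-\bfm$ and the rows of $\eps\St(\nabla\bfu)-\bfm\otimes\bfm/\vr-p(\vr)\mathbb I$. By \eqref{eq:en} they are bounded in $X_1$ uniformly in $\eps$, and \eqref{eq:main} with $l=1$ applies.
\end{proof}

\subsection{Pressure estimates}
For the rest of the paper $1<\gamma<2$, and $r,q,\vartheta,\sigma$ are as in \eqref{eq:r}--\eqref{eq:sigma}. The higher integrability of the pressure comes from the continuity equation alone.

\begin{Lemma}\label{lem:dens}
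Let $n\le\infty$, and let $0\le\vr\in X_1$ solve \eqref{eq:lin} with $f=\Div\bfF$. Assume that $\|\vr(0)\|_{L^\gamma}\le C_0$ and that $\int_{\TN}|\bfF|^2/\vr\dx\le C_0$ almost everywhere on $\Omega\times I$. Then
\begin{equation}\label{eq:dens}
\|\vr\|_{X_q}+[\vr]_{\sigma,r}\le C(C_0).
\end{equation}
\end{Lemma}

\begin{proof}
Note that $\frac1r=\frac12+\frac1{2q}$ and $\frac1r-\frac1q=1-\frac1r$. By \eqref{eq:sigma} there is $\iota>0$ with $N(\frac1r-\frac1q+\iota)<\sigma$.

Suppose that $\|\vr\|_{X_{q_i}}\le C$ for some $1\le q_i\le q$. This is true for $q_0=1$ by conservation of mass. Define $r_i\in[1,r]$ by $\frac1{r_i}=\frac12+\frac1{2q_i}$. H\"older's inequality gives $\|\bfF\|_{L^{r_i}}^2\le C_0\|\vr\|_{L^{q_i}}$. As $r_i\le\gamma$, Theorem~\ref{thm:lin} yields $[\vr]_{\sigma,r_i}\le C$. By \eqref{eq:emb} we obtain $\|\vr\|_{X_{q_{i+1}}}\le C$, where
\[
\frac1{q_{i+1}}-\frac1q=\max\Big\{0,\frac1{r_i}-\frac1r-\iota\Big\}=\max\Big\{0,\frac12\Big(\frac1{q_i}-\frac1q\Big)-\iota\Big\}.
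\]
After finitely many steps $q_i=q$, and then $r_i=r$.
\end{proof}

In particular, every dissipative martingale solution satisfies \eqref{eq:dens}, uniformly in $\eps$.

\section{The approximate system}\label{s:4}

Fix $\eps\in(0,1]$ and a stochastic basis carrying $W$. For $n\in\N$ and $R\ge1$ we consider
\begin{equation}\label{eq:app}
\begin{aligned}
\dd\vr+\Div\big(\vr T_R(\bfu)\big)\dt&=\delta_n\Delta\vr\dt+\sum_{k\in\KK_n}\Div(\vr\bfQ_k)\circ\dd W_k,\\
\dd\bfm+\big[\Div\big(\bfm\otimes T_R(\bfu)\big)+\chi_R\nabla p(\vr)\big]\dt&=\big[\delta_n\Delta\bfm+\eps\Div\St(\nabla\bfu)\big]\dt\\
&\qquad+\sum_{k\in\KK_n}\Div(\bfm\otimes\bfQ_k)\circ\dd W_k,
\end{aligned}
\end{equation}
where $\bfm=\vr\bfu$ and $\chi_R=\chi(|\bfu|/R)$. The initial data are $e^{\Delta/n}(\vr_0,\bfm_0)$. They are smooth, with positive density of mass $M$, and their energy is at most $\mathscr E_0$ by Jensen's inequality.

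The diffusion $\delta_n\Delta$ is the It\^o correction of the omitted modes, so both equations have the form \eqref{eq:lin}. The factor $\chi_R$ in front of the pressure preserves the energy balance.

\subsection{Solvability}

\begin{Proposition}\label{prop:app}
System \eqref{eq:app} has an adapted solution on $I$ which is continuous in time and smooth in space, with $\vr>0$. Almost surely, for all $t\in I$,
\begin{equation}\label{eq:enapp}
\mathscr E(\vr(t),\bfm(t))+\int_0^t\!\int_{\TN}\Big(\eps\St(\nabla\bfu):\nabla\bfu+\delta_n\vr|\nabla\bfu|^2+\delta_nP''(\vr)|\nabla\vr|^2\Big)\dxt'\le\mathscr E_0 .
\end{equation}
Moreover, for every smooth $\phi:\R^N\to\R$,
\begin{equation}\label{eq:ren}
\begin{aligned}
&\dd\big(\vr\phi(\bfu)\big)+\big[\Div\big(\vr\phi(\bfu)T_R(\bfu)\big)+\chi_R\,\phi'(\bfu)\cdot\nabla p(\vr)\big]\dt\\
&\qquad=\big[\kappa\Delta\big(\vr\phi(\bfu)\big)+\eps\Div\big(\St(\nabla\bfu)\phi'(\bfu)\big)-\mathscr D_\phi\big]\dt+\sum_{k\in\KK_n}\Div\big(\vr\phi(\bfu)\bfQ_k\big)\,\dd W_k,
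\end{aligned}
\end{equation}
where $\phi'$ is the gradient of $\phi$ and
\[
\mathscr D_\phi=\sum_{i,j,l}\partial_i\partial_l\phi(\bfu)\,\partial_ju_l\,\big(\delta_n\vr\,\partial_ju_i+\eps\St_{ij}(\nabla\bfu)\big).
\]
\end{Proposition}

\begin{proof}
We use the flow transformation as in \cite{BFHM}. With $\bfphi$ from \eqref{eq:flow}, the system for $\eta=\vr\circ\bfphi$ and $\bfv=\bfu\circ\bfphi$ is
\begin{align*}
\partial_t\eta-\delta_n\Delta^{\bfphi}\eta&=-\Div^{\bfphi}\big(\eta T_R(\bfv)\big),\\
\partial_t\bfv-\delta_n\Delta^{\bfphi}\bfv-\frac\eps\eta\Div^{\bfphi}\St(\nabla^{\bfphi}\bfv)&=\big(2\delta_n\nabla^{\bfphi}\log\eta-T_R(\bfv)\big)\cdot\nabla^{\bfphi}\bfv-\chi(|\bfv|/R)\nabla^{\bfphi}P'(\eta).
\end{align*}
For fixed $\omega$ and $\eta>0$ this is a quasilinear parabolic system with a symmetric positive definite principal symbol. The coefficients coming from $\bfphi$ are smooth in space and H\"older continuous in time. Schauder estimates and the contraction principle give a unique local classical solution.

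It extends to $I$ by the following pathwise bounds from linear parabolic theory \cite{Ar,DHP,LSU}. The first equation is scalar and in divergence form, and its drift $T_R(\bfv)$ is bounded by $2R$. Hence $\eta$ is bounded above, bounded away from zero and H\"older continuous. As the leading coefficients are continuous, we also have $\nabla\eta\in L^l_{t,x}$ for every $l<\infty$. These bounds are uniform on the interval of existence.

The second equation is then a linear parabolic system with H\"older continuous leading coefficients. Its first order coefficients and its source lie in $L^l_{t,x}$ with $l>N+2$. Maximal regularity bounds $\partial_t\bfv$ and $\nabla^2\bfv$ in $L^l_{t,x}$, so $\nabla\bfv$ is H\"older continuous. Schauder estimates, first for $\eta$ and then for $\bfv$, exclude blow-up. Differentiating in $x$ gives spatial smoothness, and uniqueness gives adaptedness.

The functions $\eta$ and $\bfv$ are $C^1$ in time, so the ordinary chain rule applies to $\eta\phi(\bfv)$ and to $P(\eta)$. Furthermore,
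\[
\dd\psi(\bfphi)=\kappa_n(\Delta\psi)(\bfphi)\dt-\sum_{k\in\KK_n}(\bfQ_k\cdot\nabla\psi)(\bfphi)\,\dd W_k .
\]
The product rule applied to $\int\vr\phi(\bfu)\psi\dx=\int\eta\phi(\bfv)\psi(\bfphi)\dx$ gives \eqref{eq:ren}. The choices $\phi=1$ and $\phi=u_i$ give \eqref{eq:app}. Finally, integrate \eqref{eq:ren} with $\phi=|\bfu|^2/2$ over $\TN$ and add
\[
\frac{\dd}{\dd t}\int_{\TN}P(\vr)\dx+\delta_n\int_{\TN}P''(\vr)|\nabla\vr|^2\dx=\int_{\TN}T_R(\bfu)\cdot\nabla p(\vr)\dx .
\]
The pressure terms cancel, and \eqref{eq:enapp} follows.
\end{proof}

\subsection{Uniform bounds}
The momentum equation is conservative up to the source $\mathbf g=(1-\chi_R)\nabla p(\vr)$. By \eqref{eq:enapp}, the function $\vr^{\gamma/2}$ is bounded in $L^\infty_tL^2_x\cap L^2_tW^{1,2}_x\subset L^3_{t,x}$ by a deterministic constant $C_n$ which does not depend on $R$ or $\eps$. Splitting according to whether $\vr\le L$, we find for every $L>0$
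\[
\int_I\!\int_{\{|\bfu|>R\}}\vr^\gamma\dxt\le CL^{\gamma-1}R^{-2}+C_nL^{-\gamma/2}.
\]
We also have $|\mathbf g|\le2a\,\vr^{\gamma/2}|\nabla\vr^{\gamma/2}|\mathbf 1_{\{|\bfu|>R\}}$. So we can fix a deterministic $R=R_n\ge n$ such that
\begin{equation}\label{eq:g}
\|\mathbf g\|_{L^1(I\times\TN)}\le1/n\qquad\prst\text{-a.s.}
\end{equation}
We call the corresponding solution the $n$-th approximation, and write $\bfU=(\vr,\bfm)$.

Lemma~\ref{lem:dens} applies with $\bfF=-\vr T_R(\bfu)$. The components of $\bfm$ solve \eqref{eq:lin} with the source
\[
\Div\big(\eps\St(\nabla\bfu)-\bfm\otimes T_R(\bfu)-p(\vr)\mathbb I\big)+\mathbf g,
\]
whose flux is bounded in $X_1$ by \eqref{eq:enapp}. By linearity, \eqref{eq:main}, \eqref{eq:source} and \eqref{eq:g}, we obtain
\begin{equation}\label{eq:unif}
\|\vr\|_{X_q}\le C,\qquad\|D_h\vr\|_{X_r}\le C|h|^\sigma,\qquad\E\int_I\|D_h\bfU\|_{L^1}\dt\le C|h|^\sigma,
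\end{equation}
uniformly in $n$ and $\eps$.

\subsection{Cancellation of concentrations}
We first show that the pressure exerts almost no force on the fast part of the fluid. Let $T_K'$ be the Jacobian matrix of $T_K$.

\begin{Lemma}\label{lem:young}
Let $K\ge1$, let $B$ be an entry of $\mathbb I-T_K'$, and let $\bfe$ be a unit vector. Then the $n$-th approximation satisfies
\[
\E\int_I\bigg|\int_{\TN}\psi\,B(\bfu)\,\bfe\cdot\nabla p(\vr)\dx\bigg|\dt\le CK^{-\beta}\|\psi\|_{C^1},\qquad\beta=2\big(\sigma(1+\vartheta)-1\big).
\]
\end{Lemma}

\begin{proof}
Assume $\|\psi\|_{C^1}=1$. The function $B$ is bounded by $C$ and has Lipschitz constant $C/K$. It vanishes for $|\bfu|\le K$ and is constant for $|\bfu|\ge2K$. Considering the cases $|\bfu'|\le4K$ and $|\bfu'|>4K$ separately, we see that
\[
|B(\bfu)-B(\bfu')|\le C\,\frac{|\bfu-\bfu'|}{1+|\bfu'|}.
\]
For two states $\bfU,\bfU'$ with positive densities we have $\vr(\bfu-\bfu')=(\bfm-\bfm')-(\vr-\vr')\bfu'$. Therefore
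\begin{equation}\label{eq:B}
|B(\bfu)-B(\bfu')|\le C\min\Big\{1,\frac{|\bfU-\bfU'|}{\vr}\Big\}\le C\,\frac{|\bfU-\bfU'|^\vartheta}{\vr^\vartheta}.
\end{equation}

In this proof $h\in(0,1]$ is a scalar and $D_{\pm h}$ stands for $D_{\pm h\bfe}$. Put
\[
G_h=|D_h\vr|\,\big(\vr+\vr(\cdot+h\bfe)\big)^{\gamma-1-\vartheta}.
\]
The mean value theorem gives
\begin{equation}\label{eq:Dp}
|D_hp(\vr)|\le CG_h\big(\vr^\vartheta+|D_h\vr|^\vartheta\big).
\end{equation}
For any non-negative random function $g$,
\begin{equation}\label{eq:G}
\E\int_I\!\int_{\TN}G_h\,g^\vartheta\dxt\le C\,\E\int_I\|D_h\vr\|_{L^r}\|\vr\|_{L^q}^{\gamma-1-\vartheta}\|g\|_{L^1}^\vartheta\dt\le Ch^\sigma\Big(\E\int_I\|g\|_{L^1}\dt\Big)^{\vartheta}.
\end{equation}
The first step is H\"older's inequality in $x$, with the identity in \eqref{eq:exps}. The second uses \eqref{eq:unif} and H\"older's inequality on $\Omega\times I$, which applies because $\frac12+\frac{\gamma-1-\vartheta}2+\vartheta=\frac{\gamma+\vartheta}2<1$.

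Now consider
\[
\mathscr P_h=\frac1h\int_{\TN}\psi\,B(\bfu)\,D_hp(\vr)\dx .
\]
Since $\vr$ is smooth, $\mathscr P_h$ converges as $h\to0$ to the integral $\mathscr P_0$ which we have to estimate. A change of variables shows that
\[
\mathscr P_{2h}-\mathscr P_h=\frac1{2h}\int_{\TN}D_{-h}\big(\psi B(\bfu)\big)\,D_hp(\vr)\dx .
\]
By \eqref{eq:B} and \eqref{eq:Dp}, the modulus of the integrand is at most
\[
CG_h\big(h\vr^\vartheta+|D_{-h}\bfU|^\vartheta+|D_h\vr|^\vartheta\big).
\]
So \eqref{eq:G} and \eqref{eq:unif} give $\E\int_I|\mathscr P_{2h}-\mathscr P_h|\dt\le Ch^{\sigma(1+\vartheta)-1}=Ch^{\beta/2}$. The exponent is positive by \eqref{eq:sigma}. Summing over $h/2,h/4,\dots$ we obtain
\[
\E\int_I|\mathscr P_h-\mathscr P_0|\dt\le Ch^{\beta/2}.
\]

On the other hand, $|B(\bfu)|\le C\mathbf 1_{\{|\bfu|>K\}}$ and $\int_{\{|\bfu|>K\}}\vr\dx\le2\mathscr E_0K^{-2}$. Using \eqref{eq:Dp} and \eqref{eq:G} once more,
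\[
\E\int_I|\mathscr P_h|\dt\le Ch^{\sigma-1}\big(K^{-2\vartheta}+h^{\sigma\vartheta}\big).
\]
The choice $h=K^{-2}$ completes the proof.
\end{proof}

\begin{Proposition}\label{prop:res}
For $1\le K\le n/2$, the residuals of the $n$-th approximation satisfy
\begin{align}
\E\sup_{t\in I}|\mathscr C(t,\psi)|&\le C\big(n^{-1}+\delta_n^{1/2}\big)\|\psi\|_{C^1},\label{eq:resC}\\
\E\sup_{t\in I}|\mathscr M_K(t,\bfpsi)|&\le C\big(K^{-\beta}+\delta_n^{1/2}\big)\|\bfpsi\|_{C^2}.\label{eq:resM}
\end{align}
\end{Proposition}

\begin{proof}
The field $\bfz_K=\bfm-\vr T_K(\bfu)$ obeys $|\bfz_K|\le\vr|\bfu|^2/K$, so that
\begin{equation}\label{eq:z}
\sup_{t\in I}\|\bfz_K\|_{L^1}\le2\mathscr E_0/K\qquad\text{for all }K\ge1 .
\end{equation}
By \eqref{eq:app}, the residual $\mathscr C$ consists of the integral of $-\bfz_{R_n}\cdot\nabla\psi$ and of the stochastic integrals with $k\notin\KK_n$. Thus \eqref{eq:resC} follows from \eqref{eq:z}, \eqref{eq:tail} and the Burkholder--Davis--Gundy inequality.

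Next we use \eqref{eq:ren} for the components of $T_K$, and denote by $\mathscr D_K$ the vector of the resulting terms $\mathscr D_\phi$. As $2K\le R_n$, we have $\chi_R=1$ and $T_R(\bfu)=\bfu$ on the support of $T_K$. Testing with $\bfpsi$ and subtracting the result from $\mathscr M_K$, we find, with $\mathbb B=\mathbb I-T_K'(\bfu)$,
\begin{align*}
\mathscr M_K(t,\bfpsi)&=\int_{\TN}\bfz_K\cdot\bfpsi\dx\Big|_0^t-\kappa\int_0^t\!\int_{\TN}\bfz_K\cdot\Delta\bfpsi\dxt'\\
&\quad+\sum_{k\in\KK_n}\int_0^t\!\int_{\TN}\bfz_K\otimes\bfQ_k:\nabla\bfpsi\dx\,\dd W_k+\sum_{k\notin\KK_n}\int_0^t\!\int_{\TN}\bfm\otimes\bfQ_k:\nabla\bfpsi\dx\,\dd W_k\\
&\quad+\int_0^t\!\int_{\TN}\big(\eps\,\mathbb B\,\St(\nabla\bfu):\nabla\bfpsi-\mathscr D_K\cdot\bfpsi\big)\dxt'+\int_0^t\!\int_{\TN}\bfpsi\cdot\mathbb B\,\nabla p(\vr)\dxt' .
\end{align*}
As before, the first two lines contribute at most $C(K^{-1}+\delta_n^{1/2})\|\bfpsi\|_{C^2}$. Since $|\mathbb B|\le C|\bfu|/K$ and the second derivatives of $T_K$ are bounded by $C/K$,
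\[
\eps|\mathbb B\,\St(\nabla\bfu)|+|\mathscr D_K|\le\frac CK\big(\eps|\bfu||\nabla\bfu|+\eps|\nabla\bfu|^2+\delta_n\vr|\nabla\bfu|^2\big).
\]
By \eqref{eq:u} and \eqref{eq:enapp}, the integral of this over $I\times\TN$ is at most $C/K$. The last term is covered by Lemma~\ref{lem:young}. As $\beta<1$, this proves \eqref{eq:resM}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:5}

The two parts of the theorem follow from the same argument. We consider a sequence $(\bfU_j,\bfu_j,W_j)$ of one of two kinds.
\begin{itemize}
\item[(A)] The viscosity $\eps>0$ is fixed, and $\bfU_j$ is the $j$-th approximation from Section~\ref{s:4}.
\item[(B)] The $\bfU_j$ are solutions with viscosities $\eps_j\to0$, as in Theorem~\ref{thm:main}(b). In this case we set $\eps=0$.
\end{itemize}
In both cases the energy inequality \eqref{eq:en} holds, and
\begin{equation}\label{eq:both}
\|\vr_j\|_{X_q}\le C,\qquad\E\int_I\|D_h\bfU_j\|_{L^1}\dt\le C|h|^\sigma .
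\end{equation}
This is \eqref{eq:unif} in case (A). In case (B) it follows from Lemma~\ref{lem:dens} and Theorem~\ref{thm:reg}.

Let $\mathscr C^j$ and $\mathscr M_K^j$ be the residuals of $\bfU_j$, computed with the limit viscosity $\eps$. For each finite $K$,
\begin{equation}\label{eq:resj}
\lim_{j\to\infty}\E\sup_I|\mathscr C^j(\cdot,\psi)|=0,\qquad\limsup_{j\to\infty}\E\sup_I|\mathscr M_K^j(\cdot,\bfpsi)|\le CK^{-\beta}\|\bfpsi\|_{C^2}.
\end{equation}
In case (A) this is Proposition~\ref{prop:res}. For case (B), observe that
\begin{equation}\label{eq:diff}
\mathscr M_K(t,\bfpsi)-\mathscr M_\infty(t,\bfpsi)=\int_0^t\!\int_{\TN}\Big(\frac\bfm\vr-T_K\Big(\frac\bfm\vr\Big)\Big)\otimes\bfm:\nabla\bfpsi\dxt' .
\end{equation}
Hence \eqref{eq:resj} follows from \eqref{eq:nc} and from the bound $\|\eps_j\St(\nabla\bfu_j)\|_{L^2(I\times\TN)}\le C\sqrt{\eps_j}$. From here on the velocities $\bfu_j$ are needed only in case (A).

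\subsection{Stochastic compactness}
By the energy inequality, $\bfU_j(t)$ stays in a fixed closed ball $\mathscr B$ of $L^\gamma\times L^{\frac{2\gamma}{\gamma+1}}$. In case (A), by \eqref{eq:u}, $\bfu_j$ lies in a fixed closed ball $\mathscr B_{\bfu}$ of $L^2(I;W^{1,2})$. With their weak topologies both balls are compact metric spaces. We use the Polish path space
\[
\mathfrak X=C(I;\mathscr B)\times\mathscr B_{\bfu}\times C(I)^{\N},
\]
dropping the middle factor in case (B).

Each Fourier coefficient of $\bfU_j-\bfU_j(0)$ is a sum of three terms. The first is the time integral of a function bounded in $L^2(I)$. The second is an It\^o integral whose integrand is bounded in $\ell^2$. The third, present only in case (A), is a continuous process bounded by $1/j$, see \eqref{eq:g}. All these bounds are deterministic. By Kolmogorov's criterion the laws of each coefficient are tight on $C(I)$. The Fourier coefficients generate the topology of $\mathscr B$, so the joint laws are tight on $\mathfrak X$.

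Skorokhod's theorem provides, along a subsequence, random variables with the same laws such that
\begin{equation}\label{eq:sk}
(\tilde\bfU_j,\tilde\bfu_j,\tilde W_j)\to(\tilde\bfU,\tilde\bfu,\tilde W)\quad\text{in }\mathfrak X,\quad\tilde\prst\text{-a.s.}
\end{equation}
We equip the limit with the usual augmentation of the filtration generated by $\tilde\bfU$, $\int_0^{\,\cdot}\tilde\bfu\dt$ and $\tilde W$, and do the same for each $j$. The independence of the increments of $W_j$ from the past is a property of the joint law, and it survives \eqref{eq:sk}. So $\tilde W_j$ and $\tilde W$ are Wiener processes for these filtrations.

The stochastic integrals in the residuals have continuous adapted integrands, and are limits in probability of Riemann sums. Their joint law with the other variables is therefore unchanged. Consequently the energy inequality, \eqref{eq:both} and \eqref{eq:resj} hold on the new space.

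The limit has the initial value $(\vr_0,\bfm_0)$ and a non-negative density. It satisfies \eqref{eq:en} for all $t$, by convexity and weak lower semicontinuity.

\subsection{Strong convergence of density and momentum}
For fixed $\ell$, \eqref{eq:sk} and dominated convergence give $\tilde\bfU_j*\zeta_\ell\to\tilde\bfU*\zeta_\ell$ in $L^1(\tilde\Omega\times I\times\TN)$. By \eqref{eq:both}, the distance between $\tilde\bfU_j$ and $\tilde\bfU_j*\zeta_\ell$ in this space is at most $C\ell^\sigma$. Hence
\[
\tilde\bfU_j\to\tilde\bfU\quad\text{in }L^1(\tilde\Omega\times I\times\TN),
\]
and almost everywhere along a further subsequence.

By \eqref{eq:both} the densities are bounded in $L^{\min\{2,q\}}(\tilde\Omega\times I\times\TN)$, and $\min\{2,q\}>\gamma$. So the functions $\tilde\vr_j^{\,\gamma}$ are uniformly integrable. By H\"older's inequality and the energy bound, so are the functions
\[
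|\tilde\bfm_j|^{\frac{2\gamma}{\gamma+1}}=\big(\tilde\vr_j^{\,\gamma}\big)^{\frac1{\gamma+1}}\big(|\tilde\bfm_j|^2/\tilde\vr_j\big)^{\frac\gamma{\gamma+1}}.
\]
Vitali's theorem gives \eqref{eq:strong}. In particular $p(\tilde\vr_j)\to p(\tilde\vr)$ in $L^1(\tilde\Omega\times I\times\TN)$.

For finite $K$ we also have
\begin{equation}\label{eq:conv}
T_K(\tilde\bfm_j/\tilde\vr_j)\otimes\tilde\bfm_j\to T_K(\tilde\bfm/\tilde\vr)\otimes\tilde\bfm\quad\text{in }L^1(\tilde\Omega\times I\times\TN).
\end{equation}
Indeed, these functions are bounded by $2K|\tilde\bfm_j|$. They converge almost everywhere on $\{\tilde\vr>0\}$ by continuity, and on $\{\tilde\vr=0\}$ because $\tilde\bfm=0$ there.

In case (A) we pass to the weak limit in
\[
\frac{\tilde\bfm_j}{1+\tilde\vr_j}=\frac{\tilde\vr_j}{1+\tilde\vr_j}\,\tilde\bfu_j
\]
and obtain $\tilde\bfm=\tilde\vr\tilde\bfu$.

\subsection{The limit equations}
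We recall \cite[Lemma 2.1]{DGT}. If Wiener processes converge uniformly in probability, and integrands adapted to the respective filtrations converge in probability in $L^2(I;\ell^2)$, then the stochastic integrals converge in probability in $L^2(I)$. By \eqref{eq:sk} and $\sum_k\|\bfQ_k\|_{L^\infty}^2<\infty$, this applies to the stochastic integrals in the residuals.

The other linear terms converge by \eqref{eq:sk}, the pressure by \eqref{eq:strong}, and the truncated convective term by \eqref{eq:conv}. For fixed test functions and finite $K$, a subsequence of the residuals therefore converges almost everywhere on $\tilde\Omega\times I$ to the residuals $\tilde{\mathscr C}$, $\tilde{\mathscr M}_K$ of the limit. These are continuous in time. Fatou's lemma and \eqref{eq:resj} give
\begin{equation}\label{eq:final}
\tilde{\mathscr C}(\cdot,\psi)=0,\qquad\tilde\E\sup_I|\tilde{\mathscr M}_K(\cdot,\bfpsi)|\le CK^{-\beta}\|\bfpsi\|_{C^2}.
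\end{equation}

Only now do we let $K\to\infty$. The function $|\tilde\bfm|^2/\tilde\vr$ is integrable over $\tilde\Omega\times I\times\TN$. By \eqref{eq:diff} and dominated convergence,
\[
\tilde\E\sup_I\big|\tilde{\mathscr M}_K(\cdot,\bfpsi)-\tilde{\mathscr M}_\infty(\cdot,\bfpsi)\big|\to0 .
\]
Together with \eqref{eq:final} this yields $\tilde{\mathscr M}_\infty(\cdot,\bfpsi)=0$. Thus the limit is a dissipative martingale solution with viscosity $\eps$.

In case (A), \eqref{eq:diff} turns \eqref{eq:final} into \eqref{eq:nc}. The constants are those of Proposition~\ref{prop:res}, which do not depend on $\eps$. This proves part (a) of Theorem~\ref{thm:main}, and case (B) proves part (b).\qed

\begin{thebibliography}{99}

\bibitem{Ag} A. Agresti: On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{Ar} D. G. Aronson: Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 607--694.

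\bibitem{BG} M. Bagnara, L. Galeati: Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise. arXiv:2601.05982.

\bibitem{BFM} D. Barbato, F. Flandoli, F. Morandin: Uniqueness for a stochastic inviscid dyadic model. \emph{Proc. Amer. Math. Soc.} 138 (2010), 2607--2617.

\bibitem{BP} A. Benedek, R. Panzone: The spaces $L^p$, with mixed norm. \emph{Duke Math. J.} 28 (1961), 301--324.

\bibitem{BBM} R. Boadi, D. Breit, T. C. Moyo: Compressible Euler equations with transport noise. arXiv:2511.20131.

\bibitem{BFHM} D. Breit, E. Feireisl, M. Hofmanov\'a, P. B. Mucha: Compressible fluids excited by space-dependent transport noise. arXiv:2504.10256.

\bibitem{BFHZ} D. Breit, E. Feireisl, M. Hofmanov\'a, E. Zatorska: Compressible Navier--Stokes system with transport noise. \emph{SIAM J. Math. Anal.} 54 (2022), 4465--4494.

\bibitem{CCVW} G. Chen, J. Cheng, A. F. Vasseur, Y. Wang: Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations. arXiv:2610.10341.

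\bibitem{CG} G.-Q. Chen, J. Glimm: Kolmogorov-type theory of compressible turbulence and inviscid limit of the Navier--Stokes equations in $\R^3$. \emph{Phys. D} 400 (2019), 132138.

\bibitem{CP} G.-Q. Chen, M. Perepelitsa: Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow. \emph{Comm. Pure Appl. Math.} 63 (2010), 1469--1504.

\bibitem{CM} M. Coghi, M. Maurelli: Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216.

\bibitem{DGT} A. Debussche, N. Glatt-Holtz, R. Temam: Local martingale and pathwise solutions for an abstract fluids model. \emph{Phys. D} 240 (2011), 1123--1144.

\bibitem{DHP} R. Denk, M. Hieber, J. Pr\"uss: Optimal $L^p$-$L^q$-estimates for parabolic boundary value problems with inhomogeneous data. \emph{Math. Z.} 257 (2007), 193--224.

\bibitem{DM} R. J. DiPerna, A. Majda: Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow. \emph{J. Amer. Math. Soc.} 1 (1988), 59--95.

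\bibitem{DGP} T. D. Drivas, L. Galeati, U. Pappalettera: Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a: On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola: Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180 (2010), 1--53.

\bibitem{FL} F. Flandoli, D. Luo: High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021), 309--363.

\bibitem{Ga} L. Galeati: On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020), 833--868.

\bibitem{GGM} L. Galeati, F. Grotto, M. Maurelli: Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668.

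\bibitem{GLP} L. Galeati, E. Luongo, U. Pappalettera: Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

\bibitem{Ho} D. D. Holm: Variational principles for stochastic fluid dynamics. \emph{Proc. R. Soc. A} 471 (2015), 20140963.

\bibitem{Kr} R. H. Kraichnan: Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11 (1968), 945--953.

\bibitem{Kry} N. V. Krylov: An analytic approach to SPDEs. In: \emph{Stochastic Partial Differential Equations: Six Perspectives}, Amer. Math. Soc., 1999, 185--242.

\bibitem{Ku} H. Kunita: \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{LV} I. Lacroix-Violet, A. Vasseur: Global weak solutions to the compressible quantum Navier--Stokes equation and its semi-classical limit. \emph{J. Math. Pures Appl.} 114 (2018), 191--210.

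\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva: \emph{Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{Li} P.-L. Lions: \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}. Oxford University Press, 1998.

\bibitem{LT} D. Luo, B. Tang: Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus. arXiv:2611.12003.

\bibitem{PW} P. I. Plotnikov, W. Weigant: Isothermal Navier--Stokes equations and Radon transform. \emph{SIAM J. Math. Anal.} 47 (2015), 626--653.

\bibitem{Ro} K. Rowan: The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization. arXiv:2512.02853.

\bibitem{Su} F. Sueur: On the inviscid limit for the compressible Navier--Stokes system in an impermeable bounded domain. \emph{J. Math. Fluid Mech.} 16 (2014), 163--178.

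\bibitem{Yo} L. C. Young: An inequality of the H\"older type, connected with Stieltjes integration. \emph{Acta Math.} 67 (1936), 251--282.

\bibitem{Pre} Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$. Quoted from the bibliography of arXiv:2612.10536.

\end{thebibliography}

\end{document}
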